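\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fm{\mathfrak{m}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Alt{\operatorname{Alt}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Gal{\operatorname{Gal}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Var{\operatorname{Var}}
\newcommand\ord{\operatorname{ord}}
\newcommand\rdim{\operatorname{rdim}}
\newcommand\ed{\operatorname{ed}}
\newcommand\GL{\mathrm{GL}}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

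\begin{document}

\title[Representation dimension and essential dimension]{Representation dimension is at most exponential in essential dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any field of characteristic $0$, a finite group of essential dimension $n$ has a faithful representation of dimension at most $C^n$, where $C$ is an absolute constant.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group and $k$ a field of characteristic $0$. We write $\rdim_k(G)$ for the least dimension of a faithful $k$-linear representation of $G$. We write $\ed_k(G)$ for the essential dimension of $G$, that is, the least dimension of a faithful $G$-variety over $k$ which receives a dominant equivariant rational map from a representation. Thus $\ed_k(G)\le\rdim_k(G)$. Reichstein found an inequality in the opposite direction.

\begin{theorem}[{\cite[Theorem 2(a)]{Re}}]\label{thm.old}
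If $k$ contains a primitive root of unity whose order is the exponent of $G$, and $\ed_k(G)\le n$, then $\rdim_k(G)\le n\,j(n)$.
\end{theorem}

Here $j(n)$ is the uniform Jordan constant for rationally connected $n$-folds, which is finite by the work of Prokhorov--Shramov \cite{PS} and Birkar \cite{Bi}. Since $\Sym_{n+1}$ acts on $\PP^n$, we have $j(n)\ge(n+1)!$ for $n\ge4$. So no estimate of Jordan constants can bring the bound of Theorem~\ref{thm.old} below factorial size. Whether the roots of unity are needed was left open in \cite[Remark 4]{Re}. Our main result removes this hypothesis and gives a simply exponential bound.

\begin{theorem}\label{thm.main}
There is an absolute constant $C$ such that
\[ \rdim_k(G)\le C^{\,\ed_k(G)} \]
for every finite group $G$ and every field $k$ of characteristic $0$.
\end{theorem}

For comparison, Karpenko and Merkurjev \cite{KM} proved that
\begin{equation}\label{e.km}
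\ed_k(P)=\rdim_k(P)\quad\text{if $P$ is a $p$-group and $\zeta_p\in k$.}
\end{equation}
In general the ratio $\rdim_\CC/\ed_\CC$ is unbounded \cite{KR}. Duncan, Heath and Urech \cite{DHU} study representation dimensions of finite subgroups of Cremona groups. They prove boundedness over many fields and give an exponential lower bound. Haution \cite{Hau} bounds the representation dimension of a $p$-group acting on a variety in terms of Chern numbers.

Our proof does not use the boundedness of Fano varieties. It uses \eqref{e.km}, the classification of finite simple groups, and the two geometric statements below. The first controls the action of $G$ and of the Galois group on abelian normal subgroups. The second controls central products of groups such as $\mathrm{SL}_2(\FF_q)$.

\begin{theorem}\label{thm.fib}
Let $K$ be the function field of a unirational $k$-variety of dimension $n\ge1$, and let a finite group $G$ act on $K$ over $k$. Then there are a $G$-stable subfield $k\subset E\subset K$ of transcendence degree $<n$ and a $G$-stable $E$-subspace $V\subset K$ such that $K=E(V)$ and $\dim_EV\le4^n$.
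\end{theorem}

\begin{theorem}\label{thm.prod}
For every $a\ge1$ there is a constant $C_a$ with the following property. Let $S_1,\dots,S_j$ be non-abelian finite simple groups with $|S_i|\le\rdim_\CC(S_i)^a$. If $G=S_1\times\dots\times S_j$ acts faithfully on a rationally connected complex variety of dimension $n$, then $\log|G|\le C_a(n+4^j)$.
\end{theorem}

These are proved in Sections~\ref{s.fib} and~\ref{s.prod}. Section~\ref{s.groups} contains the group theory, and Section~\ref{s.main} combines the three. From now on $C$ denotes an absolute constant which may change from line to line.

\section{Proof of Theorem~\ref{thm.fib}}\label{s.fib}

We combine the classical method of successive adjoints with the cutting of log canonical (lc) centres, in Helmke's form \cite{He}; see also \cite{Han}. To make the centres canonical, we cut with the basis type divisors of Fujita and Odaka \cite{FO}. As in Abban--Zhuang \cite{AZ}, we use bases compatible with two filtrations at once.

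Below, valuations are divisorial and $A(v)$ is the log discrepancy of $v$. A $\QQ$-ideal is a formal product of ideals with non-negative rational exponents.

\begin{lemma}\label{lem.lc}
Let $\fa$ be a $\QQ$-ideal which is lc at a smooth point $x$.

(a) The intersection of two lc centres through $x$ contains an lc centre through $x$.

(b) If $\{x\}$ and $F\supsetneq\{x\}$ are lc centres, there are lc places $v$ with centre $x$ for which $v(I_F)/v(\fm_x)$ is arbitrarily large.
\end{lemma}

\begin{proof}
Part (a) is \cite[Proposition 1.5]{Ka}. For (b), take a log resolution of $\fa$, $I_F$ and $\fm_x$ which carries lc places with both centres. For $0<\epsilon\ll\eta\ll1$, the non-klt divisors of $\fa^{1-\epsilon}I_F^\eta$ on it are the lc places of $\fa$ with centre in $F$. By the Koll\'ar--Shokurov connectedness theorem, their union is connected over $x$. Hence one of them, $D'$, with centre $x$, meets another, $D$, with a different centre. Take the monomial valuations with weight $1$ on $D'$ and large weight on $D$.
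\end{proof}

\emph{Step 1: a minimal linear system.} Call a finite-dimensional $G$-stable $k$-subspace $W\subset K$ \emph{birational} if the ratios of its elements generate $K$. Such a $W$ defines a model $X\subset\PP(W^*)$ of $K$ on which $G$ acts. Let $Y\to X$ be a resolution, let $L=W\mathcal O_Y$ be the pull-back of $\mathcal O(1)$, and put $W^\dagger=H^0(Y,K_Y+L)$. We regard $W^\dagger$ as a subspace of $K$ by means of $dz_1\wedge\dots\wedge dz_n$, where the $z_i$ form a transcendence basis of $K^G$. It is independent of $Y$, hence $G$-stable.

Fix a smooth projective model $Y_0$ of $K$, and a free rational curve $\gamma$ on it over $\overline k$. The degree on $\gamma$ of the mobile part of $W$ is a non-negative integer. If $W^\dagger\ne0$, the degree of $W^\dagger$ is smaller, since $K_{Y_0}\cdot\gamma<0$. Choose a birational $W$ of least degree. Then $W^\dagger$ is not birational.

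\emph{Step 2: a canonical chain of subvarieties.} Extend scalars to an algebraically closed field $\Omega$ of infinite transcendence degree over $k$. Call $x\in X(\Omega)$ \emph{generic} if it lies over the generic point of $X$. All such points are conjugate under $\Aut(\Omega/k)$. Fix one, and consider valuations whose centre contains $x$. We construct irreducible subvarieties
\[ X_\Omega=F_0\supsetneq F_1\supsetneq\dots\supsetneq F_m=\{x\} \]
and functions $\Psi_i(v)\le A(v)$, starting with $\Psi_0=0$.

Suppose that $\dim F_i>0$. Let $I_i$ be the ideal of $F_i$, and let $N_i\ge1$ be minimal such that $I_i(N_i)$ is globally generated. Let $r_i$ be the dimension of $W_i=W_\Omega|_{F_i}$. To a basis of $W_i$ attach the $\QQ$-ideal
\[ \fa_i=\prod_s\big((s^{N_i})+I_i\big)^{1/(N_ir_i)}, \]
where $s$ runs through the basis. Let $\phi_i(v)$ be the maximum of $v(\fa_i)$ over all bases. It is attained by every basis compatible with the filtration $s\mapsto\min(N_iv(s),v(I_i))$ of $W_i$. Two filtrations have a common compatible basis, so
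\begin{equation}\label{e.two}
\text{one basis attains the maximum for any two given valuations.}
\end{equation}
Put
\[ t_i=\inf_{\phi_i(v)>0}\frac{A(v)-\Psi_i(v)}{\phi_i(v)},\qquad\Psi_{i+1}=\Psi_i+t_i\phi_i . \]
Thus $t_i$ is the infimum, over all choices of bases, of the lc threshold at $x$ of $\fa_i$ with respect to $\prod_{l<i}\fa_l^{t_l}$. Thresholds take finitely many values in a family of finite type, so $t_i$ is rational and the infimum is attained.

By \eqref{e.two} and Lemma~\ref{lem.lc}(a), there is a smallest one among the centres of the valuations with $\Psi_{i+1}(v)=A(v)$. This is $F_{i+1}$. It is properly contained in $F_i$, because so is the centre of any $v$ with $\phi_i(v)>0$.

The construction commutes with $G$ and with $\Aut(\Omega/k)$. In particular $t_i$ and $\dim F_i$ do not depend on $x$. Moreover,
\begin{equation}\label{e.fibre}
F_i(y)=F_i(x)\quad\text{for every generic }y\in F_i(x).
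\end{equation}
Indeed, by induction $\Psi_i$ is given by the same formula for $x$ and $y$. Hence $F_i(y)\subset F_i(x)$ by minimality, and the dimensions agree.

Let $E_i\subset k(x)=K$ be the field of definition of $F_i(x)$ over $k$. It is $G$-stable. By \eqref{e.fibre}, the generic points of $X$ lying on $F_i(x)$ are exactly the conjugates of $x$ over $E_i$. They are dense in $F_i(x)$, so $F_i$ is the locus of $x$ over $E_i$. Consequently $x$ is a smooth point of $F_i$, the transcendence degree of $K/E_i$ is $\dim F_i$, and $r_i=\dim_{E_i}E_iW$.

It now suffices to show that $r_i\le4^n$ for some $i<m$. Assume the contrary.

\emph{Step 3: $\sum t_i<1$.} Let $\sigma_i$ be the average order of vanishing at $x$ of a basis of $W_i$ compatible with $\ord_x$. At most as many of its members have order $e$ as there are monomials of degree $e$ in $\dim F_i$ variables. By convexity,
\[ r_i2^{-\sigma_i}\le\sum_s2^{-\ord_xs}\le2^{\dim F_i}, \]
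so $\sigma_i>n$. Put $\beta_i=\min_v(A(v)-\Psi_i(v))/v(\fm_x)$. Then $\beta_0=n$ and $\beta_m=0$, and it is enough to prove that $\beta_{i+1}\le\beta_i-t_i\sigma_i$.

There are valuations $v$ computing $\beta_i$ with $v(I_i)/v(\fm_x)$ arbitrarily large. For $i=0$ take $\ord_x$. For $i>0$, apply \eqref{e.two} to a valuation computing $\beta_i$ and to one defining $F_i$, and then apply Lemma~\ref{lem.lc}(b) to $\fm_x^{\beta_i}\prod_{l<i}\fa_l^{t_l}$. For such a $v$ we have $\phi_i(v)\ge\sigma_iv(\fm_x)$, which gives the inequality.

\emph{Step 4: the contradiction.} Let $y\ne x$ be generic, and let $i$ be the first index for which $F=F_i(y)$ differs from $F_i(x)$. Then $x\notin F$ by \eqref{e.fibre}, and $\Psi_i$ is the same for $x$ and $y$. By \eqref{e.two} we can choose the bases at $x$ so that $\fa=\prod_{l<m}\fa_l^{t_l}$, which is lc at $x$, has $x$ as an lc centre and is not klt along $F$.

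For $0<\epsilon\ll\eta\ll1$, let $\mathcal J$ be the multiplier ideal of $\fa^{1-\epsilon}(\fm_xI_F)^\eta$ on $Y_\Omega$. Its zero set contains $y$ and has $x$ as an isolated point. Each ideal $(s^{N_l})+I_l$ is generated by sections of $N_lL$, the divisor $L$ is nef and big, and $\sum t_l<1$. Nadel's theorem therefore gives $H^1(Y_\Omega,\mathcal J\otimes\mathcal O(K_Y+L))=0$.

Hence some element of $W^\dagger_\Omega$ vanishes at $y$ and not at $x$. Thus $W^\dagger$ is birational, contrary to Step 1. \qed

\begin{corollary}\label{cor.char}
In the setting of Theorem~\ref{thm.fib}, let $A$ be a product of abelian minimal normal subgroups of $G$ which acts faithfully on $K$. Then $\Hom(A,\overline k^*)$ is generated by a union of at most $n$ sets, each of which has at most $4^n$ elements and is stable under $G\times\Gal(\overline k/k)$.
\end{corollary}

\begin{proof}
Let $A_0$ be the kernel of the action of $A$ on $E$, and write $A=A_0\times A_1$ with $A_1$ normal in $G$. The eigenspaces of $A_0$ in $V\otimes_k\overline k$ are vector spaces over the field $E\otimes_k\overline k$, so there are at most $4^n$ of them. They are permuted by $G\times\Gal(\overline k/k)$, and their characters generate the dual of $A_0$. Now apply induction to $A_1$ and $E$.
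\end{proof}

\section{Proof of Theorem~\ref{thm.prod}}\label{s.prod}

By the equivariant minimal model program (see \cite{BCHM,PS}), we may assume that $G$ acts on a Mori fibre space. Some of the $S_i$ act trivially on the base, and their product acts faithfully on a general fibre. The product of the others acts faithfully on the base. By induction on the dimension, it suffices to treat the case where $G\subset\Aut(X)$ for a Fano $n$-fold $X$ with terminal singularities. We will study the heat flow on its smooth locus $M$.

\subsection*{The metric}
Let $\theta$ be the curvature of a $G$-invariant Fubini--Study metric on $-K_X$. Let $\psi=\log\sum|s_l|^2\le-1$, where the $s_l$ are sections of a multiple of $-K_X$ which cut out $X\setminus M$. Let $(Y,\omega_Y)$ be a K\"ahler log resolution of their ideal, isomorphic to $X$ over $M$. In this section $A$ denotes a large constant depending on these data. We use the following known facts.

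\begin{itemize}
\item There is a $G$-invariant current $\omega=\theta+dd^c\varphi$ with $\varphi$ bounded, which on $M$ is a K\"ahler metric with $\operatorname{Ric}\omega=\theta\ge0$ \cite{EGZ}.
\item The Laplacian estimate gives $e^{A\psi}\omega_Y\le\omega\le e^{-A\psi}\omega_Y$ on $M$; see \cite[Section 3]{EGZ} and \cite[Appendix B]{BBEGZ}.
\item $(M,\omega)$ has finite diameter and satisfies a Sobolev inequality $\|f\|_q\le A\|f\|_{W^{1,2}}$ for some $q>2$ \cite{GPSS}.
\end{itemize}
Functions are integrated against the volume of $\omega$, normalized to have mass $1$.

We need the eigenfunctions of $\Delta$ to have bounded gradient. This is the main point in showing that such spaces satisfy the RCD condition \cite{Ho,Sz}, and RCD spaces of this kind are used in the recent work of Fu and Song \cite{FS}. We claim no novelty for the statement, and give a direct proof.

\begin{lemma}\label{lem.cut}
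The compactly supported functions $\eta_R=\min(1,(2+\psi/R)_+)$ satisfy $\int\psi^2|\nabla\eta_R|^2\to0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
It suffices to show that $\int|\nabla\psi|^2<\infty$. Put $\psi_R=\max(\psi,-R)$ and $\sigma=A\theta+dd^c\psi_R\ge0$. Integrating by parts on $Y$,
\[ \int d\psi_R\wedge d^c\psi_R\wedge\omega^{n-1}\le\int(-\psi_R)\,\sigma\wedge\omega^{n-1}. \]
Replacing one factor $\omega$ by $\theta$ changes the right side by $\int\varphi\,(\sigma-A\theta)\wedge\sigma\wedge T$, where $T$ is a product of copies of $\omega$ and $\theta$. This is bounded independently of $R$, because $\varphi$ is bounded.

It remains to see that $d\psi\wedge d^c\psi\wedge\theta^{n-1}$ is integrable. The function $\psi$ has logarithmic poles along the exceptional divisors $\{z=0\}$ of $Y$. Their images have dimension at most $n-2$, so the smooth form $dz\wedge d\bar z\wedge\theta^{n-1}$ is $O(|z|)$. This gives integrability.
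\end{proof}

In particular $C_c^\infty(M)$ is dense in $W^{1,2}(M)$, and $P_t=e^{t\Delta}$ is a Markov semigroup. By the Sobolev inequality, $P_t$ maps $L^2$ to $L^\infty$. So the spectrum is discrete and the eigenfunctions are bounded.

\begin{lemma}\label{lem.bdd}
Let $\xi$ be a smooth section of a Hermitian bundle on $M$ with a unitary connection $\nabla=\nabla'+\nabla''$. Suppose that $\xi,\nabla''\xi\in L^2$, that $|\xi|\le e^{-A\psi}$, and that $\frac12\Delta|\xi|^2\ge|\nabla\xi|^2-\lambda|\xi|^2$ for some $\lambda\ge0$. Then $\xi$ is bounded.
\end{lemma}

\begin{proof}
Put $w=\log(1+|\xi|^2)$, $\alpha=\sqrt2\,e^{-w/2}|\nabla'\xi|$ and $\beta=\sqrt2\,e^{-w/2}|\nabla''\xi|$. Then $|\nabla w|=\sqrt2\,|\partial w|\le\alpha+\beta$, and therefore
\[ \Delta w\ge\alpha^2+\beta^2-|\nabla w|^2-2\lambda\ge-2\beta|\nabla w|-2\lambda . \]
Let $\Phi(w)=e^w$ for $w\le T$ and $\Phi(w)=e^T(1+w-T)$ for $w\ge T$. Multiply by $\eta_R^2\Phi(w)$, integrate by parts and apply Cauchy--Schwarz. This gives
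\[ \int\eta_R^2\Phi'|\nabla w|^2\le8\int\frac{\Phi^2}{\Phi'}\big(|\nabla\eta_R|^2+\beta^2\big)+4\lambda\int e^w . \]
Here $\Phi^2/\Phi'\le\min(2e^w,e^T(1+w)^2)$ and $w\le A|\psi|$. Let $R\to\infty$, using Lemma~\ref{lem.cut}, and then let $T\to\infty$. We find that $u=e^{w/2}$ lies in $W^{1,2}$. Kato's inequality gives $\Delta u\ge-\lambda u$. Hence $u\le e^\lambda P_1u$, which is bounded.
\end{proof}

\begin{proposition}\label{prop.grad}
$|\nabla P_tf|\le P_t|\nabla f|$ for every $f\in W^{1,2}(M)$.
\end{proposition}

\begin{proof}
First let $\Delta f=-\lambda f$. Choose a complete K\"ahler metric $\omega'$ on $M$, and put $\omega_\epsilon=\omega+\epsilon\omega'$. Let $\Box_\epsilon=2\bar\partial^*\bar\partial$ be formed with the metric $\omega_\epsilon$ and our fixed measure, and let $u_\epsilon=(1+\lambda)(1+\Box_\epsilon)^{-1}f$. The $L^2$-norms of $u_\epsilon$, $\bar\partial u_\epsilon$ and $\Box_\epsilon u_\epsilon$ are bounded independently of $\epsilon$.

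Since $\omega_\epsilon$ is complete, the Bochner--Kodaira formula applies to $\bar\partial u_\epsilon$. Its curvature term is the Ricci form of the measure, namely $\theta\ge0$. Hence $\|\nabla''\bar\partial u_\epsilon\|\le\|\bar\partial^*\bar\partial u_\epsilon\|$ is bounded too. By elliptic regularity, a subsequence of the $u_\epsilon$ converges in $C^\infty_{\rm loc}$ to a function $u$. By Fatou's lemma, $u$, $\bar\partial u$ and $\nabla''\bar\partial u$ lie in $L^2$. The difference $h=u-f$ satisfies $\Delta h=h$.

By the Laplacian estimate, the ball of radius $e^{A\psi(x)}$ about $x$ is relatively compact in $M$, and its volume is at least a fixed power of $e^{\psi(x)}$. The Li--Schoen mean value inequality and the Cheng--Yau gradient estimate (see \cite{Li}) then give $|h|,|\nabla f|\le e^{-A\psi}$.

Lemma~\ref{lem.bdd} shows that $h$ is bounded. So $\int\eta_R^2|h|^2\le\int|h|^2|\nabla\eta_R|^2\to0$, and $h=0$. Thus $\nabla''\bar\partial f\in L^2$. By Bochner's formula, Lemma~\ref{lem.bdd} now applies to $\xi=\bar\partial f$. Hence real eigenfunctions have bounded gradient.

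If $f$ is a finite sum of eigenfunctions, then $(\epsilon+|\nabla P_tf|^2)^{1/2}$ is a bounded subsolution of the heat equation. Thanks to the cut-offs $\eta_R$, the maximum principle applies to it, and gives the inequality for $f$. Such $f$ are dense in $W^{1,2}$.
\end{proof}

By the usual semigroup interpolation \cite[Sections 4.7 and 5.6]{BGL}, Proposition~\ref{prop.grad} implies the local Poincar\'e inequalities
\begin{equation}\label{e.poinc}
2t|\nabla P_tf|^2\le P_t(f^2)-(P_tf)^2\le2tP_t|\nabla f|^2
\end{equation}
and Wang's inequality $(P_tf)^2(x)\le P_t(f^2)(y)\,e^{d(x,y)^2/2t}$. By the latter, the heat kernel $p=p_t(x,y)$ is bounded away from $0$. By the eigenfunction expansion, $p$, $\nabla_xp$, $\nabla_x\nabla_yp$ and their time derivatives are bounded. These bounds are locally uniform in $t>0$. With Lemma~\ref{lem.cut}, they justify the differentiations and integrations by parts below.

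\subsection*{Entropy}
For a subgroup $H\subset G$ put $p^H_t(x,y)=|H|^{-1}\sum_{h\in H}p_t(x,hy)$ and
\[ \ell_H=\log\frac p{p^H},\qquad D_H(x,t)=\int\ell_H\,p\,dy,\qquad s_H(x,t)=t\int\frac{|\nabla_xp^H|^2}{p^H}\,dy . \]
We have $0\le D_H\le\log|H|$. The function $D_H$ tends to $0$ as $t\to\infty$, and to $\log|H|$ as $t\to0$ if $x$ has trivial stabilizer. By convexity of relative entropy,
\begin{equation}\label{e.sub}
D_H\le D_{HH'}\le D_H+D_{H'}\quad\text{if $H$ and $H'$ commute.}
\end{equation}
We write $\Var$ for the variance with respect to $p_t(x,y)\,dy$.

\begin{lemma}\label{lem.ent}
(a) $0\le s_H\le n$, and $s_H$ is non-increasing in $t$.

(b) $t(\Delta-\partial_t)D_H=s_1-s_H$.

(c) $2t|\nabla D_H|^2\le\Var(\ell_H)\le-2t\,\partial_tD_H$.
\end{lemma}

\begin{proof}
(a) Fix a unit vector $e\in T_xM$. The function $g=\partial_e\log p^H$ of $y$ is $H$-invariant and has mean $0$. Put $J=\int g^2p^H=\Var(g)$. Both $p^H$ and $\partial_ep^H$ solve the heat equation in $y$, so
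\[ \partial_tJ=-2\int|\nabla g|^2p\le-J/t \]
by \eqref{e.poinc}. Also $\int g\,\partial_ep=J$, so \eqref{e.poinc} gives $2tJ^2\le J$. Now sum over an orthonormal basis of $T_xM$.

(b) Write $D_H=\int p\log p-\int p^H\log p^H$ and use the heat equation in $x$.

(c) We have $\nabla D_H=\int\ell_H\nabla_xp$ and $-\partial_tD_H=\int|\nabla_y\ell_H|^2p$. Apply \eqref{e.poinc} to the function $\ell_H(x,\cdot)$.
\end{proof}

Let $D_H^*(\cdot,t)$ be the maximum of $D_H(\cdot,t)$ and $P_tD_H(\cdot,t)$. Put
\[ B(\cdot,t)=P_t\big(s_1(\cdot,t)-s_1(\cdot,16t)\big)\ge0 . \]
By Lemma~\ref{lem.ent}(a), $\iint B\,dx\,dt/t\le n\log16$.

\begin{lemma}\label{lem.conv}
$D_H^*(x,t)\le4D_H(x,8t)+3B(x,t)+R_H(x,t)$, where $R_H\ge0$ and $\iint R_H^2\,dx\,dt/t\le C\log|H|$.
\end{lemma}

\begin{proof}
Fix $t$, and write $D(\tau)=D_H(\cdot,\tau)$ and $\widetilde D(\tau)=P_tD(\tau)$. By Lemma~\ref{lem.ent}(b),
\[ -\tau\widetilde D'(\tau)=P_t(s_1-s_H)(\tau)-\tau\Delta\widetilde D(\tau). \]
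By Lemma~\ref{lem.ent}(a), $P_t(s_1-s_H)(\tau)\le P_t(s_1-s_H)(\tau')+B$ whenever $t\le\tau\le8t\le\tau'\le16t$. Average over $\tau$ and $\tau'$ with respect to logarithmic measure:
\[ \widetilde D(t)-\widetilde D(8t)\le3\big(\widetilde D(8t)-\widetilde D(16t)\big)+3B+3\int_t^{16t}|\Delta\widetilde D(\tau)|\,d\tau . \]
So we can take
\[ R_H=|D(t)-\widetilde D(t)|+4|D(8t)-\widetilde D(8t)|+3\int_t^{16t}|\Delta\widetilde D(\tau)|\,d\tau . \]
By the spectral theorem, $\|f-P_tf\|_2$ and $t\|\Delta P_tf\|_2$ are at most $\sqrt t\,\|\nabla f\|_2$. Hence $\iint R_H^2\,dx\,dt/t\le C\int_0^\infty\|\nabla D(\tau)\|_2^2\,d\tau$. By Lemma~\ref{lem.ent}(c), this is at most $C\log|H|$.
\end{proof}

For $I\subset\{1,\dots,j\}$ put $G_I=\prod_{i\in I}S_i$ and $m_I=\prod_{i\in I}\rdim_\CC(S_i)$. Put $\Theta=2^{j+7}$. The next lemma combines Gowers' convolution estimate \cite{Go} with a differential inequality of the kind used by Salez \cite{Sa}.

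\begin{lemma}\label{lem.mix}
If $\log m_I\ge8D^*_{G_I}(x,t)+12$, then $D_{S_i}(x,4t)\le\Theta$ for some $i\in I$.
\end{lemma}

\begin{proof}
Put $H=G_I$ and $\Lambda=4(D_H^*(x,t)+1)$. Let $q$ equal $p_t$ where $\ell_H\le\Lambda$, and $0$ elsewhere. Let $r(y)=\int q(x,z)q(z,y)\,dz$. Then $r\le p_{2t}(x,\cdot)$. The negative part of $\ell_H$ has mean at most $1$, so Markov's inequality gives $\int r\ge1/2$.

Let $e_i$ denote averaging over $S_i$, and put $\Pi=\prod_{i\in I}(1-e_i)$. This operator projects onto irreducible representations of $H$ of dimension at least $m_I$. So $\|\Pi(f*g)\|_2\le m_I^{-1/2}\|f\|_2\|g\|_2$ for functions on the probability space $H$.

The function $h\mapsto r(hy)$ is the integral over $z$ of the convolution of $h\mapsto q(x,hz)$ with $h\mapsto q(z,hy)$. These two functions have norms at most $e^{\Lambda/2}p_t^H(x,z)$ and $e^{\Lambda/2}p_t^H(z,y)$. Hence $\int|\Pi r|\le e^\Lambda m_I^{-1/2}\le1/4$. Expanding $\Pi$, we get
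\[ r\le|\Pi r|+\sum_{\emptyset\ne J\subset I}\min\big(p_{2t},p_{2t}^{G_J}\big)(x,\cdot). \]
So for some $J\ne\emptyset$ we have $\int\min(p_\tau,p_\tau^{G_J})\,dy\ge\delta:=2^{-j-2}$ at $\tau=2t$. This persists for $\tau\ge2t$, because the heat flow contracts $L^1$.

Suppose that $D(\tau)=D_{G_J}(x,\tau)$ exceeds $\Theta$ at $\tau=4t$, and hence on $[2t,4t]$. Chebyshev's inequality gives
\[ \delta\le e^{-D/2}+4\Var(\ell_{G_J})/D^2 . \]
Since $e^{-D/2}\le\delta/2$, Lemma~\ref{lem.ent}(c) yields $\tau\,(1/D)'\ge\delta/16$. Thus $D(4t)\le16/(\delta\log2)<\Theta$, a contradiction. By \eqref{e.sub}, any $i\in J$ has the required property.
\end{proof}

We can now finish the proof. Discard the factors with $\log|S_i|\le\Theta$, which contribute at most $j\Theta$ to $\log|G|$. Put
\[ I(x,t)=\{\,i: D_{S_i}(x,8t)\le\Theta<D_{S_i}(x,4t)\,\}. \]
For almost every $x$, each remaining $i$ lies in $I(x,t)$ for a set of $t$ of logarithmic measure $\log2$. For $I=I(x,t)\ne\emptyset$, Lemmas~\ref{lem.mix} and~\ref{lem.conv} and \eqref{e.sub} give
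\[ \log m_I\le32j\Theta+12+24B(x,t)+8R_{G_I}(x,t). \]
Integrate against $dx\,dt/t$ over the set where $I\ne\emptyset$, which has measure at most $j$. Estimate the last term by Cauchy--Schwarz, using $R_{G_I}^2\le\sum_JR_{G_J}^2$. We obtain
\[ a^{-1}\log|G|\le C\Big(n+j^22^j+\sqrt{j2^j\log|G|}\Big), \]
and the theorem follows. \qed

\section{Small projective representations}\label{s.groups}

Call a finite group \emph{$n$-small} if each of its Sylow subgroups is a section of a finite subgroup of $\GL_n(\CC)$. This property passes to sections. Finite $p$-subgroups of $\GL_n(\CC)$ are monomial. From the structure of the Sylow subgroups of $\Sym_n$, we see that an $n$-small $p$-group
\begin{itemize}
\item is generated by $2n$ elements,
\item has an abelian subgroup of index at most $p^{n/(p-1)}\le2^n$, and is abelian if $p>n$,
\item has a metabelian subgroup of index at most $p^{2n/p^2}$.
\end{itemize}

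Fix a large absolute constant $m_0$. A non-abelian simple group has \emph{type A} if it is $\Alt_m$ with $m\ge m_0$. It has \emph{type L} if it is of Lie type of untwisted rank at most $20$, and \emph{type R} otherwise. For a finite group $\Gamma$, let $a(\Gamma)$ be the sum of the degrees $m$ of its composition factors of type A. Let $\lambda(\Gamma)$ be the product of the orders of those of type L. For a fixed prime $p$, let $\delta(\Gamma)$ be the sum of the dimensions of the pairwise non-isomorphic $\FF_p\Gamma$-modules which occur as chief factors of $\Gamma$.

Choose an absolute constant $p_0\ge5$ which bounds the orders of the Schur multipliers of all groups of type L. We will use the following results.
\begin{enumerate}
\item[(F1)] If $S$ has type L and $V$ is a non-trivial irreducible module in non-defining characteristic, then $|S|\le(\dim V)^C$ \cite{LS}.
\item[(F2)] For $m\ge m_0$, an irreducible $\Alt_m$-module of dimension $<m^2/5$ is a composition factor of the permutation module \cite{Ja}.
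\item[(F3)] If $S$ is non-abelian simple, $V$ is an irreducible module in characteristic $p$, and $H^1(S,V)\ne0$, then $\dim V\ge p-2$ \cite{Gu}.
\item[(F4)] A completely reducible subgroup of $\GL_d(\FF_p)$ has at most $3d/2$ composition factors of order $p$ \cite{GGLV}.
\item[(F5)] An irreducible subgroup of $\GL_d(\FF_p)$ whose non-abelian composition factors have type L has order at most $p^{Cd}$ \cite{BCP}.
\end{enumerate}

\begin{lemma}\label{lem.small}
Let $\Gamma$ be $n$-small. Then $\Gamma$ has at most $4n$ non-abelian composition factors, and the product of the orders of those of type R is at most $C^n$. Moreover $a(\Gamma)\le Cn$ and $\delta(\Gamma)\le Cn$.
\end{lemma}

\begin{proof}
Non-abelian simple groups have even order. So, modulo the solvable radical, the socle has at most $2n$ simple factors. The other non-abelian composition factors are those of a subgroup of $\Sym_{2n}$, and there are at most $2n$ of them.

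The least index of a metabelian subgroup of a Sylow $\ell$-subgroup is supermultiplicative in extensions. For $\Alt_m$ and $\ell=2$ it is at least $2^{\lfloor m/16\rfloor}$. Hence $a(\Gamma)\le Cn$.

Let $S$ be classical of rank $r>20$ over $\FF_q$, in characteristic $\ell$, and put $t=\lfloor r/10\rfloor$. A Sylow $\ell$-subgroup of $S$ contains the unitriangular $5\times5$ matrices over $M_t(\FF_q)$. The maps $z\mapsto\sum_{0\le i<t/4}a_iz^{q^i}$ of $\FF_{q^t}$ form an additive group of at least $q^{t^2/4}$ matrices, and the non-zero ones have nullity $<t/4$. A subgroup of index $<q^{t^2/4}$ therefore contains an elementary matrix $x_i$ with such a non-zero entry in each position $(i,i+1)$. Then $[[x_1,x_2],[x_3,x_4]]\ne1$. So the least metabelian index is at least $|S|^{1/C}$. Since $\sum_\ell\ell^{-2}\log\ell$ converges, the product of the orders of all such factors is at most $C^n$. There are only finitely many other groups of type R.

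To bound $\delta$ we may assume that $O_{p'}(\Gamma)=1$. An abelian normal section $B$ of $\Gamma$ contributes at most $2n$, because all its $p$-chief factors occur in $B/B^p$. The group $Q=O_p(\Gamma)$ has a characteristic abelian subgroup of index at most $4^n$ \cite[Theorem 1.41]{Is}, so it contributes at most $4n$.

The generalized Fitting subgroup contains its centralizer. Hence $\Gamma/Q$ is a subdirect product of a completely reducible group on the semisimplification of $Q/\Phi(Q)$ and a group of automorphisms of the product of the components. The first contribut at most $3n$, by (F4). Modulo inner automorphisms, the second has a normal subgroup of bounded derived length with quotient in $\Sym_{2n}$. So it contributes at most $Cn$.
\end{proof}

Call $\Gamma$ \emph{admissible} (for $p$) if each of its non-abelian composition factors either has type A with $p\nmid m$, or has type L. The second possibility is allowed only when $p>p_0$.

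\begin{lemma}\label{lem.adm}
(a) An $n$-small group $\Gamma$ has an admissible subgroup of index at most $C^n\lambda(\Gamma)$, and of index at most $C^n$ if $p>p_0$.

(b) If $\Gamma\subset\GL_d(\FF_p)$, then $\lambda(\Gamma)\le p^{Cd}$. In particular $\lambda(\Gamma)\le C^d$ if $\Gamma\subset\Sym_d$.
\end{lemma}

\begin{proof}
For each non-abelian simple group $S$, choose a self-normalizing subgroup $B_S$ whose conjugacy class is $\Aut(S)$-invariant. Apply the Frattini argument to the chief factors of $\Gamma$, from the top down. This gives a subgroup of index $\prod[S:B_S]$ in which each composition factor $S$ is replaced by those of $B_S$. We may take for $B_S$ the group $S$ itself, or the normalizer of a Sylow $2$-subgroup, which is solvable. In type A we may also take $\Alt_{m-1}$.

Part (a) now follows from Lemma~\ref{lem.small}. For (b), remove the factors of types A and R, and apply (F5) to the irreducible constituents.
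\end{proof}

Let $\mu\subset\CC^*$ be the group of $p$-power roots of unity, and let $c\in H^2(\Gamma,\mu)$. A \emph{$c$-representation} is a non-zero complex representation of the corresponding central extension $\widetilde\Gamma$ on which $\mu$ acts by its natural character. Let $d(\Gamma,c)$ be the least degree of a $c$-representation with traces in $\QQ(\mu)$. Let $b(\Gamma,c)$ be the largest degree of an irreducible $c$-representation of a Sylow $p$-subgroup of $\Gamma$. For a subgroup $H$ we have
\begin{equation}\label{e.ind}
d(\Gamma,c)\le[\Gamma:H]\,d(H,c),\qquad b(H,c)\le b(\Gamma,c).
\end{equation}
For $p$-solvable groups, the next result belongs to Gajendragadkar's theory of $p$-special characters \cite{Ga}. The reduction of $H^1$ to simple groups in its proof is standard; compare \cite{AG}.

\begin{proposition}\label{prop.proj}
There is an absolute constant $C_0$ such that
\[ d(\Gamma,c)\le b(\Gamma,c)\,4^{a(\Gamma)}\,C_0^{\delta(\Gamma)} \]
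for every admissible $\Gamma$ and every $c$.
\end{proposition}

\begin{proof}
We use induction on $|\Gamma|$. Let $M$ be a minimal normal subgroup and $P$ a Sylow $p$-subgroup. If $c$ is inflated from a class $\bar c$ on $\Gamma/M$, we are done, because $b(\Gamma/M,\bar c)\le b(\Gamma,c)$. Assume that it is not.

\emph{Case 1: $M$ is not a $p$-group.} Then $H^1(M,\mu)=0$, so $c|_M\ne0$ by inflation--restriction. Admissibility forces $p=2$ and $M=\Alt_m^j$, and $c$ is non-trivial on every factor.

Pull back, along $\Gamma\to\Sym_m\wr\Sym_j\subset\Sym_{mj}$, the spin action of $\Sym_{mj}$ on the Clifford algebra by left multiplication. It has degree $2^{mj}$ and is defined over $\QQ(\sqrt2)\subset\QQ(\mu)$. Its class $c_1$ agrees with $c$ on $M$, so $c-c_1$ is inflated from some $\bar c$. Tensoring with this representation and its dual gives
\[ d(\Gamma,c)\le2^{mj}d(\Gamma/M,\bar c),\qquad b(\Gamma/M,\bar c)\le2^{mj}b(\Gamma,c). \]
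Since $a(\Gamma/M)=a(\Gamma)-mj$, we are done.

In the remaining cases $M$ is an irreducible $\FF_p\Gamma$-module. The commutator pairing of its preimage $\widetilde M$ is either non-degenerate or zero.

\emph{Case 2: the pairing is non-degenerate.} Then $M$ has a unique irreducible $c$-representation $\rho$. It has degree $e=|M|^{1/2}$ and can be written over $\QQ(\mu)$. Consider the pairs $(g,T)\in\Gamma\times\GL_e(\CC)$ such that $\det T\in\mu$ and $T\rho(u)T^{-1}=\rho(gug^{-1})$ for all $u\in\widetilde M$. They form a central extension of $\Gamma$ by $\mu$, with class $c_1$ and a representation $\rho_1$ of degree $e$. This extension contains $\widetilde M$ with the same action of $\Gamma$, so $c-c_1$ is inflated from some $\bar c$.

An automorphism of $\CC$ over $\QQ(\mu)$ multiplies $\rho_1$ by a character $\nu\colon\Gamma/M\to\mu$. Over $P$ it preserves traces, because all elements there have $p$-power order. An intertwiner commutes with $\rho$, so it is scalar. Thus $\nu|_P=1$, and so $\nu=1$.

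Hence $\rho_1$ is defined over $\QQ(\mu)$, and $d(\Gamma,c)\le e\,d(\Gamma/M,\bar c)$. Tensoring with $\rho_1$ takes irreducible $\bar c$-representations of $P/M$ to irreducible $c$-representations of $P$. So $b(\Gamma,c)\ge e\,b(\Gamma/M,\bar c)$, and we are done.

Now let $\widetilde M$ be abelian. Its characters extending the natural character of $\mu$ form an affine space $\mathcal A$ under $U=M^*$. On the stabilizer $H$ of a point of $\mathcal A$, the class $c$ is inflated from a class $\bar c$ on $H/M$. In particular, $\Gamma$ has no fixed point in $\mathcal A$. The centralizer $\Gamma_0$ of $M$ acts on $\mathcal A$ by translations, hence either transitively or trivially.

\emph{Case 3: $\Gamma_0$ acts transitively.} Then $P$ is transitive too. Clifford's correspondence gives
\[ b(\Gamma,c)\ge|M|\,b(H/M,\bar c),\quad\text{while}\quad d(\Gamma,c)\le|M|\,d(H/M,\bar c). \]
The subgroup $H\cap\Gamma_0$ is normal in $\Gamma$, and $H\Gamma_0=\Gamma$. So $H/M$ is admissible, and neither $a$ nor $\delta$ has increased. Again we are done.

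\emph{Case 4: $\Gamma_0$ acts trivially.} Then $\bar\Gamma=\Gamma/\Gamma_0$ is faithful and irreducible on $U$, and $\mathcal A$ defines a non-zero class in $H^1(\bar\Gamma,U)$. Let $N$ be a minimal normal subgroup of $\bar\Gamma$. As $U^N=0$, the class remains non-zero on $N$. So $N$ is neither a $p$-group nor a $p'$-group, and $N=S_1\times\dots\times S_j$ with $S_i\simeq S$ non-abelian simple. On each irreducible $N$-summand of $U$ some $S_i$ has no invariants. Hence the class remains non-zero on some $S_i$, say on $S_1$.

Put $U_i=[U,S_i]$, and let $Z_1$ be the centralizer of $S_1$ in $\bar\Gamma$. The $Z_1$-module $H^1(S_1,U)=H^1(S_1,U_1)$ has a non-zero invariant, and it is a subquotient of a sum of copies of $U_1$. So $U_1$ has a trivial $Z_1$-composition factor. Since $Z_1\supset S_2\times\dots\times S_j$, Clifford's theorem shows that $U=\bigoplus U_i$. Then $U_1$ is irreducible under the normalizer of $S_1$, so $Z_1$ acts trivially on $U_1$. In particular $\bar\Gamma\subset\Aut(S)\wr\Sym_j$.

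We claim that
\begin{equation}\label{e.dim}
\dim U_1\ge3,\qquad\log|S|\le C\dim U_1 .
\end{equation}
Choose an irreducible $S$-summand $V$ of $U_1\otimes\overline\FF_p$ with $H^1(S,V)\ne0$. In type A, the permutation module is semisimple and has no $H^1$, since $p\nmid m$. So (F2) gives \eqref{e.dim}. In type L we have $\dim V\ge p-2\ge3$ by (F3), and (F1) settles the case of non-defining characteristic.

Finally, let $S$ be defined over $\FF_{p^f}$, and let $V$ have $e$ Galois conjugates. Then $\dim U_1\ge e\dim V$, and Steinberg's tensor product theorem gives $\dim V\ge2^{f/e}$. Hence
\[ \log|S|\le Cf\log p\le Ce\log^2(\dim V+2)\le C\dim U_1 . \]
This proves \eqref{e.dim}.

By Lemma~\ref{lem.adm}, $\bar\Gamma\cap\Sym_j$ has an admissible subgroup $\bar H$ of index at most $C^j$. Its preimage $H\subsetneq\Gamma$ is admissible. We have $a(H)\le a(\Gamma)+Cj$ and, by \eqref{e.dim},
\[ [\Gamma:H]\le C^j|\Aut(S)|^j\le C^j|S|^{2j}\le C^{\dim M}. \]
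The stabilizer of $i$ in $\bar H$ centralizes $S_i$, so it acts trivially on $U_i$. Hence $M|_H$ is a sum of copies of the permutation module $\FF_p^j$. The $p$-chief factors of $\bar H$ have total dimension at most $j$. Therefore
\[ \delta(H)\le\delta(\Gamma)-\dim M+2j\le\delta(\Gamma)-\tfrac13\dim M . \]
If $C_0$ is large enough, \eqref{e.ind} and the induction hypothesis for $H$ complete the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm.main}}\label{s.main}

Let $n=\ed_k(G)\ge1$. Then $G$ acts faithfully on a unirational $k$-variety of dimension $n$. By the Lefschetz principle and by taking quotients, every section of $G$ acts faithfully on a complex unirational $n$-fold.

By \eqref{e.km}, every Sylow subgroup of $G$ embeds in $\GL_n(\CC)$, so $G$ is $n$-small. Applying \eqref{e.km} to cyclic subgroups, we also get
\begin{equation}\label{e.cyc}
[k(\zeta_{p^r}):k(\zeta_p)]\le n\quad\text{if $G$ has an element of order $p^r$.}
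\end{equation}
This degree is a power of $p$, so it equals $1$ when $p>n$.

\emph{Step 1: primes $p>n$.} Let $A$ be the product of the minimal normal $p$-subgroups of $G$, for all $p>n$. Let $\chi$ be one of the at most $n4^n$ generating characters of $A$ given by Corollary~\ref{cor.char}, and let $T$ be its stabilizer in $G$.

The Sylow $p$-subgroups of $T$ are abelian for $p>n$. By transfer, each $p$-primary component of $\chi$ extends to a linear character of $T$ of $p$-power order. So $\chi$ extends to a linear character whose order has the same prime divisors as that of $\chi$. By \eqref{e.cyc}, this character takes values in $k(\chi)$.

Restricting scalars and inducing, we get a $k$-representation of $G$ of dimension $[k(\chi):k]\,[G:T]\le16^n$. The sum of these representations is faithful on $A$ and has dimension at most $n64^n$.

The rest of the socle of $G$ is a product of at most $2n(n+1)$ minimal normal subgroups. So it remains to find, for each minimal normal subgroup $N\not\subset A$, a $k$-representation of $G$ of dimension at most $C^n$ which is non-trivial on $N$.

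\emph{Step 2: $N=S^j$ is non-abelian.} Here $j\le2n$. If $S$ has type A, use the permutation representation of degree $mj\le Cn$. Otherwise $|S|\le C^n$, by Lemma~\ref{lem.small} in type R, and by Theorem~\ref{thm.prod} and (F1) in type L. In that case let $G$ permute the union of the simple factors of $N$ by conjugation.

From now on $N$ is a $p$-group with $p\le n$. It suffices to find a character of $G$ which is non-trivial on $N$, has degree $D\le C^n$, and takes values in $\QQ(\mu)$. Indeed, by \eqref{e.cyc} its values generate an extension of $k$ of degree at most $n^2$. The values of any irreducible constituent then generate an extension of degree at most $n^2D$, and its Schur index is at most $D$. So it occurs in a $k$-representation of dimension at most $n^2D^3$.

\emph{Step 3: $p>p_0$.} By Corollary~\ref{cor.char}, some non-trivial character $\chi$ of $N$ has a stabilizer $T$ of index at most $4^n$. It defines a class $c\in H^2(T/N,\mu)$. We have $b(T/N,c)\le2^n$, because a Sylow $p$-subgroup of $T$ has an abelian subgroup of at most this index. Lemmas~\ref{lem.small} and~\ref{lem.adm}, Proposition~\ref{prop.proj} and \eqref{e.ind} give $d(T/N,c)\le C^n$. Inducing from $T$ to $G$ gives the required character.

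\emph{Step 4: $p\le p_0$.} Now $|N|\le C^n$, so every character of $N$ has a small orbit, and we can choose one with a further property.

A Sylow $p$-subgroup of $G$ has an irreducible character of degree at most $n$ which is non-trivial on $N$. Induce it to $G$. Some irreducible constituent has degree with $p$-part at most $n$, and it lies over a non-trivial character $\chi$ of $N$. Let $T$ be the quotient of $G_\chi/\ker\chi$ by its largest normal $p'$-subgroup, and let $Z$ be the image of $N$, which is central in $T$. By Clifford's correspondence, a Sylow $p$-subgroup $P$ of $T$ has a representation $\rho$ of degree at most $n$ on which $Z$ acts by $\chi$.

Let $E$ be the product of the components of $T$ whose simple quotient has type L. Then $Y=Z\cdot Z(E)$ is an abelian normal $p$-subgroup of order at most $C^n$. Choose a character $\psi$ of $Y$ occurring in $\rho$. Let $L_1,\dots,L_j$ be the components in $E$ on whose centres $\psi$ is non-trivial, and put $S_i=L_i/Z(L_i)$.

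The commuting groups $P\cap L_i$ act on the $\psi$-eigenspace of $\rho$. By transfer, $Z(L_i)$ lies in the derived subgroup of $P\cap L_i$. So none of these groups has a linear constituent there, and $p^j\le n$. Split the $S_i$ into two families of at most $\lceil j/2\rceil$ members. Since $4^{\lceil j/2\rceil}\le2n$, Theorem~\ref{thm.prod} and (F1) give
\begin{equation}\label{e.heavy}
|S_1|\cdots|S_j|\le C^n .
\end{equation}

Let $T_1$ be the stabilizer of $\psi$ in $T$, so that $[T:T_1]\le C^n$. Let $E_1$ be the product of the components in $E$ other than the $L_i$. Then $\psi$ extends to a $T_1$-invariant character of $YE_1$ which is trivial on $E_1$. This defines a class $c$ on $\Gamma=T_1/YE_1$, with $b(\Gamma,c)\le2^n$. Moreover,
\[ \lambda(\Gamma)=|S_1|\cdots|S_j|\;\lambda(T_1/E). \]

Let $T$ act on the Frattini quotient of $O_p(T)$ and on the set of all its components. The image lies in $\GL_{4n}(\FF_p)$. Since $O_{p'}(T)=1$, the kernel is solvable modulo the product of all the components. Together with Lemma~\ref{lem.small}, this shows that $T/E$ has a normal series of bounded length whose factors are solvable, or of order at most $C^n$, or subgroups of $\GL_{Cn}(\FF_p)$. The same is true of its subgroup $T_1/E$.

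As $p\le p_0$, Lemma~\ref{lem.adm}(b) gives $\lambda(T_1/E)\le C^n$. By \eqref{e.heavy}, $\lambda(\Gamma)\le C^n$. As in Step 3, we conclude that $d(\Gamma,c)\le C^n$. Inducing from the preimage of $T_1$ to $G$ completes the proof. \qed

\begin{example}\label{ex.meta}
Let $p$ be a prime, let $H\subset(\ZZ/p\ZZ)^*$, and let $H_k$ be the subgroup generated by $H$ and $\Gal(k(\zeta_p)/k)$. Corollary~\ref{cor.char} gives the explicit bound
\[ \ed_k\big((\ZZ/p\ZZ)\rtimes H\big)\ge\log_4|H_k| . \]
In particular $\ed_\QQ(\ZZ/p\ZZ)\ge\log_4(p-1)$.
\end{example}

\begin{remark}
We have not determined whether exponential growth is optimal in Theorem~\ref{thm.main}. A subexponential bound would force the essential dimension of $(\ZZ/p\ZZ)\rtimes(\ZZ/p\ZZ)^*$ to grow faster than $\log p$, and our methods do not go beyond Example~\ref{ex.meta}. Also, unlike those of \cite[Theorem 2(b)]{Re}, the representations constructed here need not be monomial.
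\end{remark}

\begin{thebibliography}{99}\small
\bibitem{AZ} H.~Abban, Z.~Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi 10 (2022).
\bibitem{AG} M.~Aschbacher, R.~Guralnick, \emph{Some applications of the first cohomology group}, J. Algebra 90 (1984).
\bibitem{BCP} L.~Babai, P.~Cameron, P.~P\'alfy, \emph{On the orders of primitive groups with restricted nonabelian composition factors}, J. Algebra 79 (1982).
\bibitem{BGL} D.~Bakry, I.~Gentil, M.~Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.
\bibitem{BBEGZ} R.~Berman, S.~Boucksom, P.~Eyssidieux, V.~Guedj, A.~Zeriahi, \emph{K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).
\bibitem{Bi} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).
\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
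\bibitem{DHU} A.~Duncan, B.~Heath, C.~Urech, \emph{Representations of finite subgroups of Cremona groups}, arXiv:2507.04474.
\bibitem{EGZ} P.~Eyssidieux, V.~Guedj, A.~Zeriahi, \emph{Singular K\"ahler--Einstein metrics}, J. Amer. Math. Soc. 22 (2009).
\bibitem{FS} X.~Fu, J.~Song, \emph{Twisted K\"ahler--Einstein metrics and orbifold fundamental groups for log canonical pair}, arXiv:2612.04996.
\bibitem{FO} K.~Fujita, Y.~Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. 70 (2018).
\bibitem{Ga} D.~Gajendragadkar, \emph{A characteristic class of characters of finite $\pi$-separable groups}, J. Algebra 59 (1979).
\bibitem{GGLV} M.~Giudici, S.~Glasby, C.~H.~Li, G.~Verret, \emph{The number of composition factors of order $p$ in completely reducible groups of characteristic $p$}, J. Algebra 490 (2017).
\bibitem{Go} W.~T.~Gowers, \emph{Quasirandom groups}, Combin. Probab. Comput. 17 (2008).
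\bibitem{GPSS} B.~Guo, D.~H.~Phong, J.~Song, J.~Sturm, \emph{Sobolev inequalities on K\"ahler spaces}, arXiv:2311.00221.
\bibitem{Gu} R.~Guralnick, \emph{Small representations are completely reducible}, J. Algebra 220 (1999).
\bibitem{Han} J.~Han, \emph{A linear bound for Fujita's freeness conjecture}, arXiv:2609.01574.
\bibitem{Hau} O.~Haution, \emph{Essential $p$-dimension and Chern numbers}, arXiv:2608.08877.
\bibitem{He} S.~Helmke, \emph{On Fujita's conjecture}, Duke Math. J. 88 (1997).
\bibitem{Ho} S.~Honda, \emph{Bakry--\'Emery conditions on almost smooth metric measure spaces}, Anal. Geom. Metr. Spaces 6 (2018).
\bibitem{Is} I.~M.~Isaacs, \emph{Finite group theory}, Amer. Math. Soc., 2008.
\bibitem{Ja} G.~James, \emph{On the minimal dimensions of irreducible representations of symmetric groups}, Math. Proc. Cambridge Philos. Soc. 94 (1983).
\bibitem{KM} N.~Karpenko, A.~Merkurjev, \emph{Essential dimension of finite $p$-groups}, Invent. Math. 172 (2008).
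\bibitem{KR} D.~Kaur, Z.~Reichstein, \emph{Essential dimension of small finite groups}, arXiv:2407.21449.
\bibitem{Ka} Y.~Kawamata, \emph{On Fujita's freeness conjecture for $3$-folds and $4$-folds}, Math. Ann. 308 (1997).
\bibitem{LS} V.~Landazuri, G.~Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra 32 (1974).
\bibitem{Li} P.~Li, \emph{Geometric analysis}, Cambridge Univ. Press, 2012.
\bibitem{PS} Y.~Prokhorov, C.~Shramov, \emph{Jordan property for Cremona groups}, Amer. J. Math. 138 (2016).
\bibitem{Re} Z.~Reichstein, \emph{The Jordan property of Cremona groups and essential dimension}, arXiv:1803.09008.
\bibitem{Sa} J.~Salez, \emph{Cutoff for non-negatively curved diffusion processes}, preprint, 2025.
\bibitem{Sz} G.~Sz\'ekelyhidi, \emph{Singular K\"ahler--Einstein metrics and RCD spaces}, preprint, 2024.
\end{thebibliography}

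\end{document}
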